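# Lipschitz regularity without a gap condition, and the sharp $(p,q)$-threshold for doubling integrands

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that bounded local minimizers of scalar convex integrals with $(p,q)$-growth are locally Lipschitz for all $1<p\le q<\infty$, provided the integrand is doubling ($\Delta_2$ and $\nabla_2$) and strictly convex in a weak quantitative sense. No radial or orthotropic structure is assumed, and Hölder coefficients are allowed. This determines, for every $p$ and every dimension, the critical $q$ for Lipschitz regularity in the doubling class. Without doubling, we remove every restriction on $p,q$ in the plane, and we determine exactly when the Bella–Schäffner bound $q/p<1+2/(n-1)$ is optimal. The main tool is a Lipschitz truncation that almost does not increase the local energy.

## 1. Introduction

Let $\Omega\subset\mathbb R^n$ be open, $n\ge2$. Let $f:\Omega\times\mathbb R^n\to[0,\infty)$ be continuous, and convex in the second variable. A *local minimizer* is a function $u\in W^{1,1}_{\rm loc}(\Omega)$ with $f(\cdot,Du)\in L^1_{\rm loc}(\Omega)$ such that
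$$\int_{\operatorname{supp}\varphi}f(x,Du)\le\int_{\operatorname{supp}\varphi}f(x,Du+D\varphi)$$
for every compactly supported $\varphi\in W^{1,1}(\Omega)$.

Write $\langle z\rangle=(1+|z|^2)^{1/2}$. For $1<p\le q<\infty$, let $\mathcal F(p,q)$ be the class of nonnegative $F\in C^2(\mathbb R^n)$ such that, for some $\nu,L>0$,
$$\nu\langle z\rangle^{p-2}I\le D^2F(z)\le L\langle z\rangle^{q-2}I .$$
The basic question of the theory is how far apart $p$ and $q$ can be if minimizers are to be locally Lipschitz. Once the gradient is bounded, classical regularity theory applies.

### Known results

* Marcellini [M1, M2] proved Lipschitz regularity for $q/p<1+2/n$. Bella and Schäffner [BS1, BS2] for $n\ge3$, and Schäffner [S] for $n=2$, improved this to
$$\frac qp<1+\frac2{n-1}.\tag{1}$$
* Examples of Giaquinta [Gia] and Marcellini [M1] show that minimizers can be unbounded when the condition
$$\frac1p-\frac1q\le\frac1{n-1}\tag{2}$$
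fails. Hirsch and Schäffner [HS] proved local boundedness under (2), for integrands satisfying $\Delta_2$.
* Bounded minimizers are Lipschitz if $q<p+2$ [BF, AT]. Thus the best general range was "(1), or (2) together with $q<p+2$". Its optimality is left open in [BS2]. When the scale of exponents is extended to linear growth, De Filippis [DF] recently constructed bounded non-Lipschitz minimizers for every gap larger than $2$.
* Wider ranges are known under special structure: for orthotropic integrands such as $\sum|z_i|^{p_i}$ [Lie, BB, BBL, LOS], and when $D^2F$ is controlled pointwise by a power of $DF$ [DKK].
* With $\alpha$-Hölder dependence on $x$, for example $f=c(x)F(z)$, De Filippis and Mingione [DM] require $q/p<1+\alpha/n$. Marcellini, Nastasi and Pacchiano Camacho [MNP] give unified a priori estimates for Lipschitz dependence on $x$. For their model $\sum a_{ij}(x)z_iz_j+|z_n|^q$ they require $q<2+4/n$.

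### New results

We use the following hypotheses, with constants $0<\nu\le1\le L$ and arbitrary $1<p\le q<\infty$.

**(H1) Growth.** $\ \nu|z|^p-L\le f(x,z)\le L(1+|z|^q)$.

**(H2) Doubling.** $\ (2+\nu)f(x,z)-L\le f(x,2z)\le L(1+f(x,z))$.

**(H3) Continuity in $x$.** For $h>L$ put $\rho(x,h)=\min\{|z|:f(x,z)\ge h\}$. For every $\varepsilon>0$ there is $h_\varepsilon$ such that
$$|f(y,z)-f(x,z)|\le\varepsilon h\quad\text{whenever}\quad h\ge h_\varepsilon,\quad f(x,z)\le h,\quad |x-y|\le\frac1{\varepsilon\rho(x,h)}.$$

**(H4) Strict convexity and Hölder dependence.** $f$ is $C^1$ in $z$, and there are $\gamma\ge2$ and $\alpha\in(0,1]$ such that, for each $i$,
$$(D_zf(x,z)-D_zf(x,z'))\cdot(z-z')\ge\nu\Big(\frac{|z_i-z_i'|}{1+|z|+|z'|}\Big)^{\gamma}\quad\text{if }|z_i|\ge L,$$
$$|D_zf(x,z)-D_zf(y,z)|\le L|x-y|^\alpha(1+|z|)^\gamma .$$

Hypothesis (H2) consists of the usual $\nabla_2$ and $\Delta_2$ conditions at infinity. It puts no restriction on $q/p$ and does not involve second derivatives. It holds, for instance, for any finite sum of nonnegative convex functions that are positively homogeneous of degrees greater than $1$.

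Hypothesis (H3) is an anisotropic analogue of conditions in [HO]. It holds whenever $|f(y,z)-f(x,z)|\le\omega(|x-y|)(1+f(x,z))$ with $\omega(0+)=0$. In particular it is void for autonomous integrands.

**Theorem 1 (no gap condition).** *Assume (H1)–(H3), and let $u$ be a local minimizer.*

*(a) If $u$ is locally bounded, then $Du\in L^s_{\rm loc}$ for every $s<\infty$.*

*(b) If $u$ is locally bounded and (H4) holds, then $u$ is locally Lipschitz.*

*(c) If (2) and (H4) hold, then $u$ is locally Lipschitz.*

Part (a) requires neither differentiability nor strict convexity. All four hypotheses hold locally in the following cases.

* $f=c(x)F(z)$, with $F\in\mathcal F(p,q)$ doubling and $c>0$ Hölder continuous. Here (2) replaces $q/p<1+\alpha/n$, whatever the Hölder exponent.
* The model of [MNP] above, with Hölder continuous, positive definite $(a_{ij})$ and any $q\ge2$.
* $\sum_i c_i(x)|z_i|^{p_i(x)}$, with Hölder continuous $c_i>0$ and $p_i>1$.
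* $|z|^p+a(x)|z|^q$, with $0\le a\in C^{0,\alpha}$ and $q<p+\alpha$. Up to its endpoint, this is the sharp range of [CM].

Now define $q_c=\infty$ if $p\ge n-1$, and
$$q_c=\max\Big\{\frac{(n-1)p}{n-1-p},\ \frac{(n+1)p}{n-1}\Big\}\qquad\text{if }1<p<n-1 .$$
The maximum equals the first entry exactly when $p\ge p_0:=2(n-1)/(n+1)$. Note that $p_0<2$.

**Theorem 2 (the sharp threshold).**

*(a) Let $F\in\mathcal F(p,q)$ satisfy (H2). If $q<q_c$, or if $q=q_c$ and $p\ge p_0$, then every local minimizer is locally Lipschitz.*

*(b) If $q>q_c$, there is a smooth $F\in\mathcal F(p,q)$ satisfying (H2) that has a local minimizer which is not locally bounded.*

**Theorem 3 (without doubling).** *Let $F\in\mathcal F(p,q)$. Every local minimizer is locally Lipschitz in each of the following cases:*

*(a) $n=2$, with no restriction on $p$ and $q$;*

*(b) $n\ge3$, $q\ge2$, and*
$$(q-p)\Big(n-2-\frac{n-1}q\Big)<2(p-1).\tag{3}$$

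For $n=2$, bound (1) reads $q<3p$. For $n=3$ it reads $q<2p$, whereas (3) covers $q\le3p-1$.

At $q=(n+1)p/(n-1)$, inequality (3) is equivalent to $q>2$, that is, to $p>p_0$. Together with Theorem 2(b), this shows that **in the full class $\mathcal F(p,q)$, the exponent in (1) is optimal if and only if $p\le p_0$.**

We do not determine the exact threshold for non-doubling integrands when $n\ge3$ and $p>p_0$. We also do not treat the endpoint $q=q_c$ for $p<p_0$, or exponential growth.

### Method

The usual Lipschitz truncation [AF] may multiply the energy by a constant on the set where it changes the function. We truncate instead by a nonlinear resolvent, which decreases every convex function of the gradient in the integral sense. Resolvents were used to respect gradient constraints by Brezis and Stampacchia [BrS]. The new point is a *local* energy inequality whose relative error is small for bounded functions. Comparing a minimizer with its truncation then shows that the tail of the energy density decays faster than any power.

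A second argument, using finite differences of all step sizes, converts integrability into a Lipschitz bound.

## 2. A truncation that almost does not increase the local energy

**Lemma 4.** *Let $\mathbb T$ be a flat $n$-torus, $p>1$, and $v\in W^{1,p}(\mathbb T)$ with $|v|\le U$. Let $h>0$, and let $G:\mathbb R^n\to[0,\infty)$ be convex and $N$-Lipschitz with $G(0)\le h/4$. Put*
$$V=\frac2h\int_{\mathbb T}\Big(G(Dv)-\frac h2\Big)_+ .$$
*There is $w\in W^{1,p}(\mathbb T)$ with*
$$|w|\le U,\qquad G(Dw)\le2h\ \text{ a.e.},\qquad |\{w\ne v\}|\le V,$$
*such that, for every $\eta\in C^\infty(\mathbb T)$,*
$$\int\eta^2G(Dw)\le\int\eta^2G(Dv)+\big(n\|D\eta\|_\infty^2+\|D^2(\eta^2)\|_\infty\big)\frac{4N^2U^2V}{h}.\tag{4}$$

**Proof.** *Step 1: smooth resolvents.* Let $v_k\to v$ in $W^{1,p}$ be mollifications, so that $|v_k|\le U$. Let $G_k$ be the sum of $\langle z\rangle/k$ and an even mollification of $G$ at scale $1/k$. Then
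$$G\le G_k\le G+(N+\langle z\rangle)/k,\qquad |DG_k|\le N+1/k,\qquad D^2G_k>0 .$$
Choose a smooth nondecreasing $\phi_k$ equal to $1/k$ on $(-\infty,h]$ and to $k$ on $[2h,\infty)$. Put $H_k=\Phi_k\circ G_k$, where $\Phi_k'=\phi_k$. Then $D^2H_k>0$.

There is a smooth solution of
$$w_k-\operatorname{div}DH_k(Dw_k)=v_k\quad\text{on }\mathbb T,\qquad |w_k|\le U .\tag{5}$$
To see this, modify $H_k$ outside the ball of radius $\|Dv_k\|_\infty+1$ so that its Hessian is bounded and uniformly positive. Then minimize $\int H_k(Dw)+\frac12(w-v_k)^2$. Comparison with constants and with translates gives $|w_k|\le U$ and $\|Dw_k\|_\infty\le\|Dv_k\|_\infty$, so the modification plays no role. Smoothness follows from De Giorgi–Nash and Schauder theory.

In Steps 2–4 we drop the index from $w_k,v_k,\phi_k$, and write
$$g=G_k(Dw),\qquad \tau=DG_k(Dw),\qquad X=DH_k(Dw)=\phi(g)\tau .$$
Thus $v-w=-\operatorname{div}X$. The symbols $o(1)$ and $O(1)$ refer to $k\to\infty$.

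*Step 2: convex energies decrease.* For smooth convex $\Theta$, convexity and two integrations by parts give
$$\int\big(\Theta(Dv)-\Theta(Dw)\big)\ge-\int D\Theta(Dw)\cdot D\operatorname{div}X=\int\operatorname{tr}\big(D^2\Theta\,D^2w\,D^2H_k\,D^2w\big)\ge0 .$$
By approximation, $\int\Theta(Dw)\le\int\Theta(Dv)$ for every convex $\Theta$. The choices $\Theta=|\cdot|^p$ and $\Theta=(G_k-h/2)_+$ yield
$$\|Dw\|_p=O(1),\qquad |\{g>h\}|\le V+o(1).\tag{6}$$

*Step 3: the local inequality.* With summation over repeated indices,
$$\int\eta^2\big(G_k(Dv)-g\big)\ge-\int\eta^2\,\tau\cdot D\operatorname{div}X=\int\eta^2\,\partial_i\tau_j\,\partial_jX_i-\int X_i\,\partial_j\big(\tau_j\,\partial_i(\eta^2)\big).$$
Let $A=D^2G_k(Dw)$. Since $D\tau=AD^2w$ and $Dg=D^2w\,\tau$,
$$\partial_i\tau_j\,\partial_jX_i=\phi(g)\,|A^{1/2}D^2wA^{1/2}|^2+\phi'(g)\,ADg\cdot Dg\ge\frac{\phi(g)}n(\operatorname{div}\tau)^2 .$$
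Therefore
$$\int\eta^2\big(G_k(Dv)-g\big)\ge\int\phi(g)\Big[\frac{\eta^2}n(\operatorname{div}\tau)^2-2\eta(\tau\cdot D\eta)\operatorname{div}\tau-D^2(\eta^2)\tau\cdot\tau\Big].$$
Taking $\eta\equiv1$ gives
$$\int\phi(g)(\operatorname{div}\tau)^2=O(1).\tag{7}$$
For general $\eta$, completing the square gives
$$\int\eta^2g\le\int\eta^2G_k(Dv)+\big(n\|D\eta\|_\infty^2+\|D^2(\eta^2)\|_\infty\big)(N+1/k)^2\int\phi(g).\tag{8}$$

*Step 4: use of boundedness.* On $\{g\le h\}$ we have $\phi(g)=1/k$ and $\phi'(g)=0$, so $w-v=k^{-1}\operatorname{div}\tau$ there. By (7),
$$\int_{\{g\le h\}}|w-v|^2=O(1/k).\tag{9}$$
Testing (5) with $w$, and using convexity, (6) and (9), we get
$$\int\phi(g)\big(g-G_k(0)\big)\le\int X\cdot Dw=\int w(v-w)\le2U^2V+o(1).$$
For large $k$ we have $G_k(0)\le h/2$. The set $\{g\le h\}$ contributes $O(1/k)$ to the left side. Hence
$$\int\phi(g)\max\{g,h\}\le4U^2V+o(1).$$
In particular,
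$$\int\phi(g)\le\frac{4U^2V}h+o(1),\qquad\int(g-2h)_+=O(1/k).\tag{10}$$

*Step 5: the limit.* Along a subsequence, $w_k\to w$ weakly in $W^{1,p}$ and almost everywhere. Since $G\le G_k$, lower semicontinuity together with (8) and (10) gives (4) and $G(Dw)\le2h$. Finally, (6) and (9) give, for every $\lambda>0$,
$$|\{|w-v|>\lambda\}|\le\liminf_k|\{|w_k-v_k|>\lambda\}|\le V.\qquad\square$$

## 3. Proof of Theorem 1(a)

The statement is local, so assume $|u|\le U$ in $\Omega$. Put $E=f(\cdot,Du)$. In this section $c,C$ depend only on $n,p,q,\nu,L,U$. The parameter $\varepsilon\le1/16$ is small in terms of these quantities, and $h\ge\max\{h_\varepsilon,8L\}$.

By (H2) and convexity,
$$f(x,z+z')\le L\big(1+f(x,z)+f(x,z')\big).\tag{11}$$
Writing $\frac{z+z'}2=\frac12\cdot\frac z2+\frac14z+\frac14(2z')$ and using both halves of (H2), we also get
$$f\Big(x,\frac{z+z'}2\Big)\le\Big(\frac12-2c_0\Big)f(x,z)+C\big(1+f(x,z')\big),\qquad c_0=c_0(\nu)>0 .\tag{12}$$

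**Lemma 5.** *There is $\Lambda\ge3$, depending only on $\nu$ and $L$, with the following property. Let $\rho=\rho(x_0,4h)$ and $d=1/(8\varepsilon\rho)$, and suppose $B_{8d}=B(x_0,8d)\subset\Omega$. Then*
$$\int_{B_d\cap\{E>\Lambda h\}}E\le C\varepsilon J,\qquad\text{where}\quad J:=\int_{B_{3d}\cap\{E>h/8\}}E .$$

**Proof.** *Step 1: freezing the integrand.* Put $F=f(x_0,\cdot)$. By (H3),
$$|f(x,z)-F(z)|\le4\varepsilon h\qquad\text{if }x\in B_{8d}\text{ and }F(z)\le4h .\tag{13}$$
In particular $f(x,z)\le8h$ for $x\in B_{8d}$ and $|z|\le\rho$. For $0<|b|\le\rho$, write $z+b=(1-s)z+s(z+b/s)$ with $s=|b|/\rho$. Then (11) gives
$$f(x,z+b)\le f(x,z)+C\frac{|b|}\rho\big(f(x,z)+h\big)\qquad(x\in B_{8d},\ z\in\mathbb R^n,\ |b|\le\rho).\tag{14}$$

Let $K=\{F\le3h\}$, and let $G$ be the supremum of all affine functions that support $F$ at a point of $K$. It has the following properties.

* $G\le F$, with equality on $K$.
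* $G\ge0$, because $K$ contains a minimum point of $F$.
* $G$ is $N$-Lipschitz with $N=Ch/\rho$, by (14).
* $G\ge3h$ outside $K$, because $G=3h$ on $\partial K$ and $G(0)\le L$.

We claim that also
$$G(z)\le f(x,z)+C\varepsilon\big(f(x,z)+h\big)\qquad(x\in B_{8d},\ z\in\mathbb R^n).\tag{15}$$
If $F(z)\le4h$, this follows from (13). Otherwise, let $\ell$ support $F$ at $z_0\in K$. Choose $s\in(0,1)$ so that $z_1=z_0+s(z-z_0)$ satisfies $F(z_1)=4h$. Since $F(z_1)-F(z_0)\ge h$, convexity and (13) give
$$\begin{aligned}f(x,z)&\ge f(x,z_0)+\frac{f(x,z_1)-f(x,z_0)}s\\&\ge F(z_0)-4\varepsilon h+(1-8\varepsilon)\frac{F(z_1)-F(z_0)}s\ \ge\ (1-8\varepsilon)\ell(z)-4\varepsilon h .\end{aligned}$$
Taking the supremum over $\ell$ proves (15).

*Step 2: truncation.* Choose $\zeta\in C_c^\infty(B_{3d};[0,1])$ with $\zeta=1$ on $B_{2d}$ and $|D\zeta|\le2/d$. Regard $v=\zeta u$ as a function on a torus of side $8d$. Since $N/d\le C\varepsilon h$, (15) gives, for small $\varepsilon$,
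$$G(Dv)\le G(Du)+G(0)+2NU/d\le2E+h/4\qquad\text{in }B_{3d}.$$
Outside $B_{3d}$ we have $G(Dv)=G(0)\le h/4$. So the quantity $V$ in Lemma 4 satisfies $hV\le4J$.

Let $w$ be given by Lemma 4, and put $S=B_{2d}\cap\{w\ne u\}$. Then $|S|\le V$, and hence
$$\int_S(E+h)\le J+2hV\le9J.\tag{16}$$
Since $G(Dw)\le2h$, we have $Dw\in K$. By (13),
$$f(x,Dw)\le G(Dw)+4\varepsilon h\le3h\qquad\text{in }B_{2d}.\tag{17}$$
Moreover $Dw=Du$ a.e. in $B_{2d}\setminus S$. Thus $B_{2d}\cap\{E>3h\}\subset S$ up to a null set.

Choose $\eta\in C_c^\infty(B_{2d};[0,1])$ with $\eta=1$ on $B_d$ and $|D\eta|^2+|D^2\eta|\le C/d^2$. Then (4) gives
$$\int_S\eta^2\big(G(Dw)-G(Du)\big)\le C\varepsilon^2hV\le C\varepsilon^2J .$$
Combining this with (15), (16) and (17),
$$\int_S\eta^2\big(f(x,Dw)-E\big)\le C\varepsilon J.\tag{18}$$

*Step 3: comparison.* Let $\varphi=\frac12\eta^2(w-u)$. Then $D\varphi=0$ a.e. outside $S$, and
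$$Du+D\varphi=(1-\eta^2)Du+\eta^2\frac{Du+Dw}2+b,\qquad b=\eta(w-u)D\eta .$$
Here $|b|\le C\varepsilon\rho\le\rho$. By convexity, (12) and (17), there is $\Lambda=\Lambda(\nu,L)\ge3$ such that
$$f\Big(x,\frac{Du+Dw}2\Big)\le\frac12E+\frac12f(x,Dw)-c_0E\,\mathbf 1_{\{E>\Lambda h\}} .$$
Minimality and (14) now give
$$0\le\int_S\big(f(x,Du+D\varphi)-E\big)\le\frac12\int_S\eta^2\big(f(x,Dw)-E\big)-c_0\int_{B_d\cap\{E>\Lambda h\}}E+C\varepsilon\int_S(E+h).$$
The lemma follows from (16) and (18). $\square$

**Conclusion of the proof.** Fix $B_R\Subset\Omega$. Put
$$T(\lambda,r)=\int_{B_r\cap\{E>\lambda\}}E,\qquad d(x)=\frac1{8\varepsilon\rho(x,4h)} .$$
By (H1), $8d(x)\le\delta(h):=C\varepsilon^{-1}h^{-1/q}$.

Suppose $r+\delta(h)\le R$. By Vitali's lemma, $B_r$ is covered by balls $B(x_i,d_i)$, with $x_i\in B_r$ and $d_i=d(x_i)$, such that the balls $B(x_i,d_i/5)$ are disjoint.

The balls $B(x_i,3d_i)$ have overlap bounded in terms of $n$. Indeed, suppose two of them meet and $d_j\le d_i$. Take $z$ with $|z|=\rho(x_i,4h)$ and $f(x_i,z)=4h$. By (13), $f(x_j,z)\ge3h$, so $f(x_j,2z)\ge6h-L\ge4h$. Hence $d_j\ge d_i/2$, and the overlap bound follows by comparing volumes.

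Summing Lemma 5 over the cover gives
$$T(\Lambda h,r)\le C\varepsilon\,T\big(h/8,\ r+\delta(h)\big).$$
Let $h_j=(8\Lambda)^jh_0$, with $h_0$ so large that $\sum_j\delta(h_j)\le R/2$. Iterating,
$$T(h_j/8,R/2)\le(C\varepsilon)^j\int_{B_R}E .$$
Neither $C$ nor $\Lambda$ depends on $\varepsilon$. Given $s<\infty$, choose $\varepsilon$ with $C\varepsilon(8\Lambda)^{s-1}<1$. Then $E\in L^s(B_{R/2})$, and (H1) finishes the proof. $\square$

## 4. From integrability to Lipschitz continuity

Fix $e\in\{\pm e_1,\dots,\pm e_n\}$. Write $\Delta_tg(x)=g(x+te)-g(x)$ and $v=\partial_eu$.

**Lemma 6.** *Let $u\in W^{1,1}_{\rm loc}(\Omega)$, $\kappa\in\mathbb R$ and $T>0$. For almost every $x$ such that $x+[0,T]e\subset\Omega$, $v(x)>\kappa$ and $\Delta_Tu(x)\le\kappa T$, and for all $\lambda\ge0$,*
$$v(x)-\kappa-\lambda\le\int_0^T\mathbf 1_{\{\Delta_tu(x)>\kappa t\}}\big(|\Delta_tv(x)|-\lambda\big)_+\frac{dt}t .$$

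**Proof.** For almost every $x$, the function $t\mapsto\Delta_tu(x)$ is absolutely continuous and has derivative $v(x)$ at $0$. Let $t_0\in(0,T]$ be the first positive time at which it equals $\kappa t$. Then $\Delta_tu(x)>\kappa t$ on $(0,t_0)$, and
$$v(x)-\kappa-\lambda=\frac1{t_0}\int_0^{t_0}\big(-\Delta_tv(x)-\lambda\big)\,dt\le\int_0^{t_0}\big(|\Delta_tv(x)|-\lambda\big)_+\frac{dt}t.\qquad\square$$

**Proposition 7.** *Assume (H1) and (H4). If $u$ is a local minimizer and $Du\in L^s_{\rm loc}$ for all $s<\infty$, then $u$ is locally Lipschitz.*

**Proof.** Convexity and (H1) give $|D_zf|\le C\langle z\rangle^{q-1}$. Hence $\sigma=D_zf(\cdot,Du)$ lies in every $L^s_{\rm loc}$, and $\operatorname{div}\sigma=0$. Also $u\in C^{0,1/2}_{\rm loc}$.

Fix $B_{2R_0}\Subset\Omega$ with $R_0\le1$, and put
$$Y(k,R)=\int_{B_R}(v-k)_+,\qquad\beta=\frac\alpha{4n\gamma}.$$
We claim that, for $k\ge L$, $R\in[R_0/2,R_0]$ and $0<\delta\le R_0/8$,
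$$Y(k+2\delta,R-2\delta)\le C\delta^{-4}\,Y(k,R)^{1+\beta},\tag{19}$$
with $C$ independent of $k,R,\delta$. Write $Y=Y(k,R)$, which we may assume positive, and $\kappa=k+2\delta$.

*Step 1: choice of $T$.* Let $u_\ell$ be the mollification of $u$ at scale $\ell\le\delta$. In $B_{R-\delta}$,
$$\partial_eu_\ell\le k+C_0Y\ell^{-n},\qquad|u-u_\ell|\le C_1\ell^{1/2},$$
where $C_1\ge1$. Set $\ell=(C_0Y/\delta)^{1/n}$ and $T=2C_1\ell^{1/2}/\delta$.

If $T>\delta$, then (19) follows from $Y(\kappa,R-2\delta)\le Y\le Y(T/\delta)^{2n\beta}$. So assume $T\le\delta$. Then $\ell\le\delta$, and
$$\Delta_Tu\le(k+\delta)T+2C_1\ell^{1/2}=\kappa T\qquad\text{in }B_{R-2\delta}.\tag{20}$$

*Step 2: a Caccioppoli inequality for each step size.* For $0<t\le T$, let $S_t=B_{R-\delta}\cap\{\Delta_tu>\kappa t\}$. Jensen's inequality gives $|S_t|\le Y/\delta$. Put
$$W_t=1+|Du|+|Du(\cdot+te)|+|\Delta_tu|/t,$$
$$\mathcal D_t(x)=\big(D_zf(x,Du(x+te))-D_zf(x,Du(x))\big)\cdot\Delta_tDu(x)\ \ge0 .$$
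The functions $W_t$ are bounded in every $L^s(B_{R-\delta})$, uniformly in $t$. By (H4),
$$|\Delta_t\sigma\cdot\Delta_tDu-\mathcal D_t|\le Lt^\alpha W_t^{\gamma+1}.$$
Test $\operatorname{div}\Delta_t\sigma=0$ with $\eta(\Delta_tu-\kappa t)_+$, where $\eta$ is a cutoff between $B_{R-2\delta}$ and $B_{R-\delta}$. Since $(\Delta_tu-\kappa t)_+\le tW_t$, we obtain
$$\int_{S_t\cap B_{R-2\delta}}\mathcal D_t\le\frac{Ct^\alpha}\delta\int_{S_t}W_t^{\gamma+q+1}.$$
Where $v>\kappa$, (H4) and Young's inequality give
$$|\Delta_tv|\le C\mathcal D_t^{1/\gamma}W_t\le Ct^{\alpha/\gamma}\big(t^{-\alpha}\mathcal D_t+W_t^2\big).$$
By Hölder's inequality, therefore,
$$\int_{S_t\cap B_{R-2\delta}\cap\{v>\kappa\}}|\Delta_tv|\le\frac{Ct^{\alpha/\gamma}}\delta|S_t|^{1-\beta}\le\frac{Ct^{\alpha/\gamma}}{\delta^2}Y^{1-\beta}.$$

*Step 3: iteration.* By (20), Lemma 6 applies with $\lambda=0$ and gives
$$Y(\kappa,R-2\delta)\le C\delta^{-2}T^{\alpha/\gamma}Y^{1-\beta}.$$
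Since $T^{\alpha/\gamma}\le C\delta^{-2}Y^{2\beta}$, this proves (19).

Apply (19) successively with $\delta_j=2^{-j-3}R_0$, starting from $(k,R_0)$. The resulting quantities satisfy $Y_{j+1}\le C\,16^jY_j^{1+\beta}$. They tend to zero if $Y_0=Y(k,R_0)$ is small enough, which holds for large $k$. Thus $\partial_eu\le k+1$ in $B_{R_0/2}$, for each of the $2n$ choices of $e$. $\square$

**Proof of Theorem 1(b) and (c).** Part (b) follows from part (a) and Proposition 7.

For (c) we use [HS, Theorem 2]: if $f$ is convex in $z$ and satisfies (H1) and the upper bound in (H2), and if (2) holds, then local minimizers are locally bounded. So (c) follows from (b). $\square$

## 5. Proof of Theorem 2

**Part (a).** Every $F\in\mathcal F(p,q)$ satisfies (H1), (H3) and (H4). For (H4), use the standard inequality
$$(DF(z)-DF(z'))\cdot(z-z')\ge c(1+|z|+|z'|)^{p-2}|z-z'|^2 .\tag{21}$$
If (2) holds, apply Theorem 1(c). In the remaining cases $n\ge3$ and (1) holds, and the conclusion is [BS2, Theorem 1].

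**Part (b).** We adapt the singular profile of [Gia, M1] and use it as a barrier. Let $m=n-1$, and set
$$(a,s)=(0,q)\quad\text{if }q\ge2,\qquad\qquad a=1-\frac{q-p}2,\quad s=\frac pa\quad\text{if }q<2 .$$
In the second case $\frac12<a<1$ and $p<s\le q<2$. Put $\lambda=p/(s-p)$. Then
$$(\lambda+1)p=\lambda s<m.\tag{22}$$
Indeed, $\lambda s$ equals $pq/(q-p)$ in the first case and $2p/(q-p)$ in the second, and $q>q_c$.

*The integrand.* Define
$$F(z)=\langle z\rangle^p+P(z),\qquad P=W^{s/2},\qquad W=N+z_n^2,\qquad N=\langle z\rangle^{2a}.$$
If $q\ge2$, then clearly $0\le D^2P\le C\langle z\rangle^{q-2}I$.

If $q<2$, then $P$ is the $\ell^{2/s}$-norm of the pair of nonnegative convex functions $(\langle z\rangle^p,|z_n|^s)$, so it is convex. Since $s<2$ and $D^2W$ is bounded,
$$D^2P\le\tfrac s2W^{s/2-1}D^2W\le C\langle z\rangle^{a(s-2)}I=C\langle z\rangle^{q-2}I .$$

In both cases $F$ is smooth, $F\in\mathcal F(p,q)$, and $F\approx1+|z|^p+|z_n|^s$. Also $F(2z)\le2^sF(z)$ and $\liminf_{|z|\to\infty}F(2z)/F(z)\ge2^p$. So (H2) holds.

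*A subsolution.* Write $x=(y,t)\in Q=\{|y|<1\}\times(0,1)$, with $y\in\mathbb R^m$ and $r=|y|$. For $A\ge1$ let
$$u_0=Ae^tr^{-\lambda}.$$
By (22), $F(Du_0)\in L^1(Q)$. With constants independent of $A$,
$$M:=\langle Du_0\rangle\approx Ar^{-\lambda-1},\qquad|D^2u_0|\lesssim Ar^{-\lambda-2},\qquad\partial_tu_0=u_0 .$$
If $q<2$, then $a(\lambda+1)=\lambda$, so $M^a\approx A^ar^{-\lambda}$ and $M^{a-1}\approx A^{a-1}r$. In both cases $W(Du_0)\approx u_0^2$.

By (22), the contribution of $\langle z\rangle^p$ to $\operatorname{div}DF(Du_0)$ is at most $CA^{p-1}r^{-\lambda(s-1)}$ in absolute value. The contribution of $P$ is
$$sW^{s/2-1}\Big[\Big(1+(s-2)\frac{u_0^2}W\Big)u_0+\mathcal R\Big],$$
where $W$, $N$ and their derivatives are evaluated at $Du_0$, and
$$\mathcal R=\tfrac12D^2N:D^2u_0+\frac{s-2}{4W}\big(D^2u_0\,DN\cdot DN+4u_0\,DN\cdot Du_0\big).$$
If $a=0$, then $\mathcal R=0$. Otherwise $|DN|\lesssim M^{2a-1}$, $|D^2N|\lesssim M^{2a-2}$ and $W\ge\max\{M^{2a},u_0^2\}$. Hence
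$$|\mathcal R|\lesssim M^{2a-2}|D^2u_0|+M^{2a}/u_0\lesssim A^{2a-2}u_0 .$$
Since $1+(s-2)u_0^2/W\ge\min\{1,s-1\}$, the contribution of $P$ is at least $cA^{s-1}r^{-\lambda(s-1)}$ for large $A$. As $s>p$, we can fix $A$ so that
$$\operatorname{div}\sigma_0\ge0\quad\text{in }Q\setminus\{y=0\},\qquad\text{where }\sigma_0=DF(Du_0).$$

*Comparison.* Let $u$ be the unique minimizer of $\int_QF(Du)$ in $u_0+W_0^{1,p}(Q)$, and let $\varphi=(u_0-u)_+$. By convexity,
$$|\sigma_0\cdot D\varphi|\le F(Du_0+D\varphi)+F(Du_0-D\varphi)\in L^1(Q).$$
The $y$-components $\sigma_0'$ of $\sigma_0$ satisfy
$$|\sigma_0'|/r\le CM^{p-1}/r\le C_A\,r^{-\lambda(s-1)}\in L^1(Q).$$
Test the subsolution inequality with $\chi(r/\varepsilon)\min\{\varphi,k\}$, where $\chi$ is a smooth cutoff equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. The two bounds above allow us to let $\varepsilon\to0$ and then $k\to\infty$. We get $\int\sigma_0\cdot D\varphi\le0$, and hence
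$$\int_{\{\varphi>0\}}\big(F(Du)-F(Du_0)\big)\ge-\int\sigma_0\cdot D\varphi\ge0 .$$
So $\max\{u,u_0\}$ is also a minimizer. By uniqueness $u\ge u_0$, and $u$ is unbounded near every point of $Q\cap\{y=0\}$. $\square$

## 6. Proof of Theorem 3

We combine Lemma 6 with the choice of good spheres from [BS1, HS] and with a duality bound on the stress in the spirit of [CKP].

Let $m=n-1$ and $q'=q/(q-1)$. The hypotheses imply
$$\frac1p<\frac1q+\frac1m.\tag{23}$$
This is clear for $n=2$. If it failed for $n\ge3$, then $m(q-p)\ge pq$. The left side of (3) would then be at least $q(p-1)\ge2(p-1)$, a contradiction.

We use three known facts.

**(I)** [Giu, Lemma 6.1]. Let $Z\ge0$ be bounded on $[r,R]$, and suppose $Z(r_1)\le\frac12Z(r_2)+A(r_2-r_1)^{-b}$ for $r\le r_1<r_2\le R$. Then $Z(r)\le C_bA(R-r)^{-b}$.

**(II)** [BS2, Proposition 1]. Let $n\ge3$ and $\mu>m/4$. Let $\mathbf a$ be a measurable symmetric matrix field on a ball $B$, with $0<\lambda_1I\le\mathbf a\le\lambda_2I$. Every $W^{1,2}(B)$ subsolution $g\ge0$ of $\operatorname{div}(\mathbf aDg)=0$ satisfies
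$$\sup_{B/2}g\le C(n,\mu)\,(\lambda_2/\lambda_1)^\mu\Big(\frac1{|B|}\int_Bg^2\Big)^{1/2}.$$

**(III)** If $\frac12\le r\le1$, $s\ge1$ and $\beta_s:=\frac1q+\frac1m-\frac1s>0$, then
$$\|\psi\|_{L^q(\partial B_r)}\le C\,\mathcal H^m(\{\psi\ne0\})^{\beta_s}\|\psi\|_{W^{1,s}(\partial B_r)} .$$
This follows from Hölder's inequality and the Sobolev inequality on the sphere with exponent $\max\{1,(\frac1q+\frac1m)^{-1}\}$.

**Step 0: approximation.** Subtracting an affine function from $F$ and rescaling $u$, assume $F(0)=0$, $DF(0)=0$ and $B_2\Subset\Omega$. Let $\bar u_j$ be mollifications of $u$. Choose $\varepsilon_j\in(0,1]$ with $\varepsilon_j\int_{B_1}\langle D\bar u_j\rangle^q\to0$. Put $F_j=F+\varepsilon_j(\langle z\rangle^q-1)$, and let $u_j$ minimize $\int_{B_1}F_j(Dw)$ over $w\in\bar u_j+W_0^{1,q}(B_1)$.

The $F_j$ belong to $\mathcal F(p,q)$ with uniform constants. Each has standard $q$-growth and ellipticity, so $u_j\in W^{1,\infty}_{\rm loc}\cap W^{2,2}_{\rm loc}$ [Giu, Chapter 8]. Jensen's inequality gives
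$$\limsup_j\int_{B_1}F_j(Du_j)\le\int_{B_1}F(Du).$$
By lower semicontinuity and strict convexity, $u_j\rightharpoonup u$ in $W^{1,p}(B_1)$.

We now write $u,F$ for $u_j,F_j$, and set $\sigma=DF(Du)$. "Bounded" will mean bounded uniformly in $j$.

**Step 1: $\sigma$ is bounded in $L^{q'}_{\rm loc}(B_1)$.** Since $0\le F\le C\langle z\rangle^q$, the convex conjugate $F^*$ satisfies
$$\sigma\cdot Du\ge F^*(\sigma)\ge c|\sigma|^{q'}-C.$$
For almost every $r$, we have $\int_{B_r}\sigma\cdot Du=\int_{\partial B_r}u\,\sigma\cdot x/r$.

Let $Z(r)=\int_{B_r}|\sigma|^{q'}$ and $\frac12\le r_1<r_2<1$. Choose $r\in(r_1,r_2)$ at which the surface integrals of $|\sigma|^{q'}$ and of $|u|^p+|Du|^p$ are at most three times their means over $(r_1,r_2)$. By (III) and (23),
$$Z(r_1)\le C+C(r_2-r_1)^{-2}Z(r_2)^{1/q'}\le\tfrac12Z(r_2)+C(r_2-r_1)^{-2q}.$$
Now apply (I).

**Step 2: improving integrability.** Suppose $Du$ is bounded in $L^s_{\rm loc}(B_1)$ for some $s\ge p$. We show that it is bounded in $L^{s_1}_{\rm loc}(B_1)$ whenever
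$$s_1<\min\Big\{\frac{sn}{n-1},\ p+s\beta_s\Big\}.\tag{24}$$

Fix $r_0\in[\frac12,1)$, $T=(1-r_0)/4$, $M\ge1$ and $e=\pm e_i$. For $0<t\le T$ put $\psi_t=(\Delta_tu-Mt)_+$. On $B_{r_0+T}$,
$$\|\psi_t\|_{W^{1,s}}\le C,\qquad\|\psi_t\|_{L^1}\le Ct,\qquad|\{\psi_t>0\}|\le CM^{-s},\qquad\|\Delta_t\sigma\|_{L^{q'}}\le C .$$
The same four bounds hold on $\partial B_r$, with larger constants, for a set of radii $r\in(r_0,r_0+T)$ of positive measure. On such a sphere, (III) gives $\|\psi_t\|_{L^q}\le CM^{-s\beta_s}$. By (23), $\psi_t$ is also bounded there in some $L^{\tilde q}$ with $\tilde q>q$. Interpolation with $L^1$ gives $\|\psi_t\|_{L^q}\le Ct^{\theta_0}$ for some $\theta_0>0$.

Put $\mathcal D_t=\Delta_t\sigma\cdot\Delta_tDu\ge0$. Since $\operatorname{div}\Delta_t\sigma=0$, for almost every such $r$ and every $\theta\in(0,1)$,
$$\int_{B_{r_0}\cap\{\psi_t>0\}}\mathcal D_t\le\int_{\partial B_r}\psi_t|\Delta_t\sigma|\le Ct^{\theta\theta_0}M^{-(1-\theta)s\beta_s}.\tag{25}$$

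With $v=\partial_eu$, let
$$A_e=\{x\in B_{r_0}:\ v>2M,\ \ v\ge|Du|/\sqrt n,\ \ \Delta_Tu\le MT\}.$$
Suppose $x\in A_e$ and $|\Delta_tv(x)|>v(x)/4$. Then $|\Delta_tDu(x)|$ is comparable to $1+|Du(x)|+|Du(x+te)|$. So (21) gives
$$\mathcal D_t(x)\ge c|\Delta_tDu(x)|^p\ge cM^{p-1}|\Delta_tv(x)|.$$
Apply Lemma 6 with $\kappa=M$ and $\lambda=v(x)/4$, integrate over $A_e$, and use (25). This gives
$$M^p|A_e|\le C\int_0^T\int_{B_{r_0}\cap\{\psi_t>0\}}\mathcal D_t\,dx\,\frac{dt}t\le C_\theta M^{-(1-\theta)s\beta_s}.$$
By Sobolev's inequality, $|B_{r_0}\cap\{\Delta_Tu>MT\}|\le CM^{-sn/(n-1)}$. Summing over the $2n$ directions,
$$|B_{r_0}\cap\{|Du|>2\sqrt nM\}|\le CM^{-sn/(n-1)}+C_\theta M^{-p-(1-\theta)s\beta_s}.$$
Since $\theta$ is arbitrary, the claim follows.

**Step 3: conclusion.** Let $\bar s\ge p$ be the supremum of the exponents $s$ for which $Du$ is bounded in $L^s_{\rm loc}(B_1)$. If $\bar s<\infty$, then (24) forces
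$$\bar s\Big(1-\frac1q-\frac1m\Big)\ge p-1.\tag{26}$$
For $n=2$ this is impossible. The original minimizer then has gradient in every $L^s_{\rm loc}$, and Proposition 7 proves (a).

For $n\ge3$, (3) and (26) give $\bar s>m(q-p)/2$. Choose $s\in[1,\bar s)$ and $\mu>m/4$ with
$$\vartheta:=s/2-(q-p)\mu>0.$$
Let $M(r)=1+\|Du\|_{L^\infty(B_r)}$. Fix $\frac12\le r_1<r_2\le\frac34$, and put
$$M=M(r_2),\qquad g=\Big(\partial_eu-\frac M{4\sqrt n}\Big)_+ .$$
Since $\partial_eu$ solves the linearized equation, $g$ is a subsolution in $B_{r_2}$ for the matrix field equal to $D^2F(Du)$ on $\{g>0\}$ and to $M^{p-2}I$ elsewhere. This field has ellipticity ratio at most $CM^{q-p}$. Also $\int_{B_{r_2}}g^2\le CM^{2-s}$.

Apply (II) on balls of radius $r_2-r_1$ centred in $B_{r_1}$, for all $2n$ directions. With Young's inequality,
$$M(r_1)\le1+\tfrac14M+C(r_2-r_1)^{-n/2}M^{1-\vartheta}\le\tfrac12M(r_2)+C(r_2-r_1)^{-b}$$
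for some $b>0$. By (I), $\|Du_j\|_{L^\infty(B_{1/2})}$ is bounded uniformly in $j$. Letting $j\to\infty$ proves (b). $\square$
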